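\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\hs{\widehat{\sigma}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\br}{br}

\title{Almost minimal cobordisms between all torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} We show that the locally flat cobordism distance between any two torus knots exceeds the Levine--Tristram signature bound by at most $10$. For the topological 4-genus of a torus knot, the excess is at most $3$. As an application, the topological 4-genus of large torus knots is asymptotically half their Seifert genus. We also extend a formula of Baader, Lewark, Misev and Tru\"ol for the distance between thin and thick torus knots to every braid index, and find its optimal range.
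\end{abstract}

\maketitle

\section{Introduction}

The topological 4-genus $g_4(K)$ of a knot $K$ is the least genus of a locally flat oriented surface in the 4-ball with boundary $K$. It satisfies $\hs(K)\leq 2g_4(K)$, see~\cite{Po}, where
$$\hs(K)=\max\{|\sigma_\omega(K)| : \omega\in S^1,\ \Delta_K(\omega)\neq 0\}$$
is the maximal Levine--Tristram signature away from the roots of the Alexander polynomial. Baader, Banfield and Lewark~\cite{BBL} proved that this bound determines $g_4$ for torus knots of braid index $3$, and up to one for braid index $4$ and $6$. They suggested that it might be sharp for all torus knots. For large braid index, however, the known upper and lower bounds differ by a positive fraction of the Seifert genus $g$. The asymptotic ratio $g_4/g$ of torus knots is at least $\frac12$, and was successively bounded above by $\frac34$ in~\cite{BFLL}, by $\frac23$ in~\cite{MC}, and by $\frac{14}{27}$ in~\cite{BBL}.

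The relative problem was taken up by Baader, Lewark, Misev and Tru\"ol~\cite{BLMT}. It concerns the \emph{cobordism distance} $d_\chi(K,J)$, which is twice the least genus of a connected, oriented, locally flat cobordism between $K$ and $J$ in $S^3\times[0,1]$. Thus $d_\chi(K,J)=2g_4(K\#-J)$, where $-J$ is the reversed mirror image of $J$. In this paper, we solve both problems up to a universal additive constant. We write $\sigma=\sigma_{-1}$, and choose signs so that $\sigma(T(2,3))=2$.

\begin{theorem}
\label{main}
For all torus knots $K$ and $J$, positive, negative or trivial:
\begin{gather*}
\hs(K\#-J)\leq d_\chi(K,J)\leq \hs(K\#-J)+10,\\
\hs(K)\leq 2g_4(K)\leq \hs(K)+6.
\end{gather*}
\end{theorem}

Here $\hs(K\#-J)$ is the maximum of $|\sigma_\omega(K)-\sigma_\omega(J)|$ away from the roots of $\Delta_K\Delta_J$, which can be computed by counting lattice points. We do not decide whether $2g_4=\hs$ holds exactly for all torus knots. Theorem~\ref{main} does confirm the approximate equality $2g_4\approx\sigma$ for fixed braid index, conjectured in~\cite{BLMT}, as well as the value of the asymptotic ratio predicted in~\cite{BBL}.

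\begin{corollary}
\label{ratio}
For all coprime positive integers $p,q$:
$$0\leq 2g_4(T(p,q))-\sigma(T(p,q))\leq 2\min\{p,q\}+4.$$
Moreover, $g_4(T(p,q))/g(T(p,q))$ tends to $\frac12$ as $\min\{p,q\}\to\infty$.
\end{corollary}

The main results of~\cite{BLMT} express $d_\chi(T(m,m+1),T(k,N))$ as a single difference of signatures, up to an error that is affine in $m$. They cover $k\in\{2,4,6\}$ with $N\geq(\frac1k+\frac2{k^3})m^2$, and $k=3$ with $N\geq\frac5{12}m^2$. An extension to all $k$ is proposed there. To state it in its optimal form, let $\mu_k$ be the unique solution in $(0,\frac1{k-1})$ of
$$(1-(k-1)\mu)^2=4\lfloor k^2/4\rfloor\,\mu,$$
and put $c(k)=(1+\mu_k)/k$. Let $\omega_k=-1$ for even $k$, and $\omega_k=e^{\pi i(k-1)/k}$ for odd $k$.

\begin{theorem}
\label{thin}
For all $k\geq2$ and $m,N\geq1$ with $\gcd(k,N)=1$ and $N\geq c(k)m^2$:
$$0\leq d_\chi(T(m,m+1),T(k,N))-\sigma_{\omega_k}(T(k,N))+\sigma_{\omega_k}(T(m,m+1))\leq 3m+2k+6.$$
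The constant $c(k)$ is optimal: if $m\to\infty$ and $N/m^2\to c$ with $0<c<c(k)$, then the middle expression grows like a positive multiple of $m^2$.
\end{theorem}

We have $c(k)<\frac1k+\frac1{k^3}$ for all $k$, so the range is larger than that of~\cite{BLMT} in each of the four known cases. For example, $c(2)=2-\sqrt2\approx0.586$ replaces $\frac34$, and $c(3)=(5-2\sqrt2)/6\approx0.362$ replaces $\frac5{12}$. Remark~\ref{allN} gives the distance for all smaller $N$ as well.

Torus knots enter the proof of Theorem~\ref{main} only through their Alexander modules, and the method applies to every knot. Let $g_\Z(K)\geq g_4(K)$ be the least genus of a locally flat surface as above whose complement has infinite cyclic fundamental group.

\begin{theorem}
\label{general}
If the Alexander module of a knot $K$ is generated by $r$ elements, then
$$\hs(K)\leq 2g_4(K)\leq 2g_\Z(K)\leq\hs(K)+3r+8.$$
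\end{theorem}

In particular, the signature bound is sharp up to a constant on the class of all knots of any given braid index or bridge number. The error cannot be removed even for positive 3-braid knots, by recent examples of Yanagida~\cite{Ya}. It must also depend on $r$, since algebraically slice knots can have arbitrarily large 4-genus~\cite{Gi}.

\begin{remark}
A remark in~\cite{BLMT} predicts, conditionally on the equality $2g_4\approx\sigma$ for $T(m,m+1)$, that thick torus knots occur as cross-sections of almost minimal surfaces for two-stranded ones. This is now unconditional. For odd $N\geq(2-\sqrt2)m^2$, Corollary~\ref{ratio} and Theorem~\ref{thin} give
$$d_\chi(T(2,N),T(m,m+1))+2g_4(T(m,m+1))\leq 2g_4(T(2,N))+5m+14.$$
\end{remark}

The upper bounds in~\cite{MC,BBL,BLMT} come from explicit sequences of null-homologous twists. Our proof is arithmetic instead. It starts from Feller and Lewark's description of $g_\Z$ by Hermitian matrices over $\Z[t^{\pm1}]$~\cite{FL}, which rests on Freedman's disc theorem. Two precursors determine the minimal size of such matrices over larger rings: Borodzik and Friedl work with real coefficients~\cite{BF2}, and Livingston works in the Witt group of $\Q(t)$ modulo torsion~\cite{Liv}. We control the torsion by a theorem of Suresh~\cite{Su}, and descend from $\Q(t)$ to $\Z[t^{\pm1}]$ by strong approximation in the manner of Eichler and Kneser~\cite{Ei,Kn}. For nonsingular forms over $\Z[t^{\pm1}]$, a splitting theorem under a similar indefiniteness assumption is due to Hambleton and Teichner~\cite{HT}.

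\section{Shrinking presentation matrices}

Let $\Lambda=\Z[t^{\pm1}]$, with the involution $\bar t=t^{-1}$. Call a Hermitian matrix $A$ over $\Lambda$ \emph{admissible} for a knot $K$ if it presents the Blanchfield pairing of $K$ and $\sign A(1)=0$. The cokernel of such a matrix is the Alexander module, and its determinant is $\Delta_K$, up to a unit. In particular, $\det A(1)=\pm1$, and the size of $A$ is even. We use two facts.
\begin{itemize}
\item Admissible matrices exist, and their minimal size is $2g_\Z(K)$ \cite[Theorem~1.1]{FL}.
\item If $A$ is admissible, then $\sign A(\omega)=\sigma_\omega(K)$ for $\omega\in S^1$, up to an overall sign depending on conventions \cite[Lemma~3.2]{BF1}.
\end{itemize}

Throughout this section, $A$ is an admissible matrix of size $n$ for $K$, and the Alexander module of $K$ is generated by $r$ elements. We put
$$l=\max\{2,\ \hs(K)+2\lfloor r/2\rfloor\},$$
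which is an even number. The matrix $A$ defines a Hermitian form $h$ on $M=\Lambda^n$, which we take to be linear in the first variable. For a $\Lambda$-algebra $R$ with involution, we write $M_R=M\otimes_\Lambda R$. A vector $v\in M_R$ is \emph{good} if $h(v,v)=0$ and $h(v,w)=1$ for some $w\in M_R$.

A good vector in $M$ allows us to shrink $A$. Indeed, $v$ and $w$ span a plane on which $h$ has determinant $-1$. This plane is an orthogonal summand, presents the trivial pairing, and has signature zero at $t=1$. Its orthogonal complement is projective, hence free~\cite{Sw}, and so yields an admissible matrix of size $n-2$.

It therefore suffices to find a good vector whenever $n$ is large. We first find isotropic vectors over $\Q(t)$, then good vectors over $\Q[t^{\pm1}]$ and over the $p$-adic completions of $\Lambda$, and finally patch these together. The \emph{Witt index} of a form over a field is the maximal dimension of a totally isotropic subspace. We write $x=t+t^{-1}$, so that $F=\Q(x)$ is the fixed field of the involution on $\Q(t)$.

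The first step is a version of Livingston's construction in~\cite{Liv}. We parametrise the open upper half of the unit circle by $x\in(-2,2)$, and denote by $S(x)$ the signature of $A$ at the corresponding point.

\begin{lemma}
\label{model}
There are nonzero polynomials $a_1,\ldots,a_l\in\Q[x]$ such that $\sum_u\sgn a_u(x)=S(x)$ for all but finitely many $x\in(-2,2)$.
\end{lemma}

\begin{proof}
Let $\xi_1<\dots<\xi_\nu$ be the roots of $\det A\in\Q[x]$ in $(-2,2)$. Away from these, $S$ is locally constant and even, and $|S|\leq\hs(K)$. If $\nu=0$, we can take $a_u=\pm1$. Otherwise, write the values of $S$ just right and left of $\xi_i$ as $s_i+j_i$ and $s_i-j_i$. Then
$$s_i\equiv j_i\pmod 2,\qquad |s_i|+|j_i|\leq\hs(K).$$
The number of negative eigenvalues changes by $-j_i$ at $\xi_i$. Hence $|j_i|$ is at most the nullity of $A$ at $\xi_i$, which is at most $r$. Moreover, $j_i$ is odd if and only if $\det A$ changes sign at $\xi_i$. The parity of $j_i$ thus depends only on the minimal polynomial $\delta$ of $\xi_i$ over $\Q$.

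For each such $\delta$, let $r_\delta\leq l$ be the maximum of $|j_i|$ over the roots $\xi_i$ of $\delta$. At each of these roots, $r_\delta-|j_i|$ is an even number between $0$ and $r$, and so at most $2\lfloor r/2\rfloor$. It follows that
\begin{equation}
\label{parity}
|j_i|\leq r_\delta,\qquad |s_i|\leq l-r_\delta,\qquad j_i\equiv r_\delta\equiv l-r_\delta\equiv s_i\pmod2.
\end{equation}
For $1\leq u\leq l$, let $b_u$ be the product of all $\delta$ with $r_\delta\geq u$. At a root $\xi_i$ of $\delta$, the polynomials $b_u$ with $u\leq r_\delta$ change sign, and the others do not vanish. By~\eqref{parity}, we can choose signs $\varepsilon_{iu}=\pm1$ such that near $\xi_i$
$$\sum_{u\leq r_\delta}\varepsilon_{iu}\sgn b_u(x)=j_i\sgn(x-\xi_i),\qquad \sum_{u>r_\delta}\varepsilon_{iu}\sgn b_u(x)=s_i.$$
Pick rational numbers $-2=z_0<\dots<z_\nu=2$ with $z_{i-1}<\xi_i<z_i$. For each $u$, some product of $\pm1$ and factors $x-z_i$ has sign $\varepsilon_{iu}$ on $(z_{i-1},z_i)$ for all $i$. Multiplying it by $b_u$ gives the desired polynomial $a_u$.
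\end{proof}

The diagonal form $\langle a_1,\ldots,a_l\rangle$ differs from $h$ by a torsion element of the Witt group. To bound its rank, we need some results on quadratic forms. Let $I^jF$ be the $j$-th power of the fundamental ideal of the Witt ring of $F$, and let $H^j$ denote Galois cohomology with coefficients $\Z/2$. Put $F'=F(\sqrt{-1})$, and let $\tau\colon F'\to F$ be given by $\tau(a+b\sqrt{-1})=b$. The transfer $\tau_*$ turns a quadratic form $\pi$ over $F'$ into the form $\tau\circ\pi$ over $F$. General references for (Q1)--(Q3) are~\cite{Lam,EKM}.
\begin{itemize}
\item[(Q1)] A form whose signature vanishes at every ordering of $F$ is torsion in the Witt ring (Pfister).
\item[(Q2)] The group $I^4F$ is torsion-free. This follows from Milnor's exact sequence $0\to I^4\Q\to I^4F\to\bigoplus_\delta I^3(\Q[x]/\delta)$, since $I^3$ of a number field is torsion-free by the Hasse--Minkowski theorem.
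\item[(Q3)] Over $F$ and $F'$, there are multiplicative isomorphisms $e_j\colon I^j/I^{j+1}\to H^j$ sending Pfister forms to the corresponding symbols~\cite{OVV}. The transfer maps $I^3F'$ to $I^3F$ and satisfies $e_3\tau_*=\cores\circ\, e_3$, and the sequence
$$H^3(F')\xrightarrow{\ \cores\ }H^3(F)\xrightarrow{\ \cup(-1)\ }H^4(F)$$
is exact~\cite{Ar}.
\item[(Q4)] For the function field of a curve over a totally imaginary number field, every element of $H^3$ is a symbol (Suresh~\cite{Su}). This applies to $F'=\Q(\sqrt{-1})(x)$.
\end{itemize}

\begin{proposition}
\label{witt}
The Witt index of $h$ over $\Q(t)$ is at least $\frac12(n-l-4)$.
\end{proposition}

\begin{proof}
Let $h'=\langle a_1,\ldots,a_l\rangle$ be the Hermitian form over $\Q(t)$ given by Lemma~\ref{model}. Diagonalise $h\perp-h'$ as $\langle c_1,\ldots,c_{n+l}\rangle$ with $c_i\in F$, keeping the entries $-a_u$. At all but finitely many points of $(-2,2)$, exactly half of the $c_i$ are negative, so $d=(-1)^{(n+l)/2}\prod c_i$ is positive there. We replace $a_1$ by $da_1$. This preserves the signs on $(-2,2)$ outside a finite set, and turns $d$ into a square. The quadratic form $\varphi=\langle c_1,\ldots,c_{n+l}\rangle$ over $F$ now lies in $I^2F$.

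Since $\Q(t)=F(\sqrt{x^2-4})$, the quadratic form $v\mapsto(h\perp-h')(v,v)$ over $F$ is
$$q=\langle1,4-x^2\rangle\otimes\varphi\in I^3F.$$
For every ordering of $F$, there is an open real interval on which $4-x^2$ and the $c_i$ have the same signs as in that ordering, by Artin's specialisation theorem. If this interval lies outside $(-2,2)$, the first factor of $q$ has signature zero. Otherwise the second factor has. So $q$ is torsion by (Q1), and (Q2) implies
\begin{equation}
\label{similar}
\langle1,-\lambda\rangle\otimes q=0\quad\text{in the Witt ring, for all }\lambda\in F^\times.
\end{equation}

Taking $\lambda=-1$ gives $e_3(q)\cup(-1)=0$. By (Q3) and (Q4), there is a 3-fold Pfister form $\pi$ over $F'$ with $e_3(q)=e_3(\tau_*\pi)$, that is, $q-\tau_*\pi\in I^4F$. The class $\tau_*\pi$ is torsion, because $\pi\perp\pi$ is hyperbolic over $F'$. Hence $q=\tau_*\pi$ in the Witt ring, by (Q2). The form $\tau_*\pi$ has dimension $16$. It is isotropic, since $\pi$ represents $1$ and $\tau(1)=0$. So the anisotropic part $q_0$ of $q$ has dimension at most $14$.

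Let $h_0$ be the anisotropic part of $h\perp-h'$. The quadratic form $v\mapsto h_0(v,v)$ is anisotropic and Witt equivalent to $q$, so it is $q_0$. The rank of $h_0$ is therefore at most $7$. Being even, it is at most $6$. By~\eqref{similar}, $q_0\cong\lambda q_0$ for all $\lambda\in F^\times$. Thus $h_0$ is either zero or represents $-a_1$, and in the latter case $h'\perp h_0$ is isotropic. As $h$ is Witt equivalent to $h'\perp h_0$, its anisotropic part has rank at most $l+4$.
\end{proof}

Next we pass from fields to Laurent polynomial rings. Let $\F$ be $\Q$ or a prime field $\F_p$. Since $\det A(1)=\pm1$, the form $h$ is nondegenerate over $\F(t)$. Let $y_\F$ be the largest integer $y\in\{0,\ldots,r\}$ such that $(\pi\bar\pi)^y$ divides $\det A$ in $\F[t^{\pm1}]$ for some prime element $\pi$.

\begin{lemma}
\label{pid}
If $h$ has Witt index at least $y_\F+j$ over $\F(t)$, then $M_{\F[t^{\pm1}]}$ contains vectors $v_1,\ldots,v_j,w_1,\ldots,w_j$ with $h(v_a,v_b)=0$ and $h(v_a,w_b)=\delta_{ab}$.
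\end{lemma}

\begin{proof}
The ring $R=\F[t^{\pm1}]$ is a principal ideal domain. Intersecting $M_R$ with a totally isotropic subspace of dimension $\rho=y_\F+j$ gives a totally isotropic direct summand of rank $\rho$. By the Smith normal form, there are bases $v_1,\ldots,v_\rho$ of this summand and $w_1,\ldots,w_{n-\rho}$ of a complement with $h(v_a,w_b)=d_a\delta_{ab}$ and $d_1\mid\dots\mid d_\rho$.

Suppose that exactly $y>0$ of the $d_a$ are not units. They have a common prime factor $\pi$. In the new basis, the matrix of $h$ has $y$ rows divisible by $\pi$. Its cokernel then needs at least $y$ generators, so $y\leq r$. Expanding the determinant along the rows and columns of the $v_a$ shows that it is divisible by $\prod d_a\bar d_a$, hence by $(\pi\bar\pi)^y$. Thus $y\leq y_\F$. So $d_1,\ldots,d_j$ are units, and we can rescale them to $1$.
\end{proof}

For a prime $p$, let $\Lambda_p$ be the $p$-adic completion of $\Lambda$. It consists of the series $\sum_{j\in\Z}a_jt^j$ with $a_j\in\Z_p$ and $a_j\to0$ as $|j|\to\infty$. It is a domain, and its elements congruent to $1$ modulo $p$ are units.

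\begin{lemma}
\label{local}
If $n\geq2r+8$, then $M_{\Lambda_p}$ contains a good vector for every prime~$p$.
\end{lemma}

\begin{proof}
A Hermitian form of rank at least $3$ over $\F_p(t)$ is isotropic. Indeed, its values on the diagonal give a quadratic form in at least $6$ variables over $\F_p(x)$, and this is a $C_2$-field~\cite{Lang}. Passing repeatedly to $v^\perp/v$ for isotropic $v$, we see that $h$ has Witt index at least $\frac12(n-2)\geq r+3$ over $\F_p(t)$. By Lemma~\ref{pid}, there are $v_1,v_2,v_3,w_1,w_2,w_3\in M$ with
$$h(v_a,v_b)\equiv0,\qquad h(v_a,w_b)\equiv\delta_{ab}\pmod p.$$

We claim that there are $v,w\in M$ and $b,d\in\Lambda_p$ with
\begin{equation}
\label{traces}
h(v,v)=p(b+\bar b),\qquad h(w,w)=d+\bar d,\qquad h(v,w)\equiv1\pmod p.
\end{equation}
For odd $p$, take $v=v_1$ and $w=w_1$. For $p=2$, note that a symmetric Laurent polynomial has the form $b+\bar b$ if its value at $t=1$ is even. The map $v\mapsto\frac12h(v,v)(1)\bmod2$ is additive on integer combinations of the $v_a$. The map $w\mapsto h(w,w)(1)\bmod2$ is additive on integer combinations of the $w_a$. So we obtain two linear forms on $\F_2^3$. Their kernels have dimension at least $2$, and hence are not orthogonal for the standard pairing on $\F_2^3$. This proves the claim.

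Multiplying $w$ by a unit of $\Lambda_p$ and adjusting $d$, we may assume $h(v,w)=1$ in~\eqref{traces}. For $z\in\Lambda_p$ we then have
$$h(v+zw,v+zw)=f+\bar f,\qquad\text{where } f=pb+z+z\bar zd.$$
The map $z\mapsto-pb-z\bar zd$ is a contraction of $p\Lambda_p$. For its fixed point $z$, the vector $v+zw$ is isotropic. It is good, since $h(v+zw,w)=1+zh(w,w)$ is a unit.
\end{proof}

The patching takes place over the rings $R_p=\Lambda_p[1/p]$, with the topology in which the sets $p^j\Lambda_p$ form a basis of neighbourhoods of zero. These rings are Euclidean. To see this, write $0\neq a\in R_p$ as $p^ja'$ with $a'\in\Lambda_p\setminus p\Lambda_p$. Let $\br(a)$ be the difference between the highest and lowest exponents in the reduction of $a'$ modulo $p$. The monomials $t^i$ with $0\leq i<\br(a)$ span $\Lambda_p/(p,a')$. By successive approximation, they span $\Lambda_p/(a')$ over $\Z_p$. Hence every element of $R_p$ is congruent modulo $a$ to a polynomial in $\Q_p[t]$ of degree less than $\br(a)$, which is either zero or has smaller $\br$ than $a$.

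Let $R$ be a $\Lambda$-algebra with involution in which $2$ is invertible. A \emph{frame} in $M_R$ consists of vectors $e_1,f_1,e_2,f_2$ with
$$h(e_i,e_j)=h(f_i,f_j)=0,\qquad h(e_i,f_j)=\delta_{ij}.$$
The planes $H_i=Re_i\oplus Rf_i$ are orthogonal summands of $M_R$. For $e\in\{e_i,f_i\}$, $u\in H_i^\perp$ and $c\in R$, the \emph{Eichler transformation} $E(e,u,c)$ is defined by
$$E(e,u,c)v=v+h(v,e)u-h(v,u)e-\bigl(\tfrac12h(u,u)+c-\bar c\bigr)h(v,e)e.$$
A direct calculation shows that it is an isometry with inverse $E(e,-u,-c)$. The next lemma is a variant of Eichler's classical transitivity criterion, see~\cite{Ei,Ba}. We include the proof because $h$ is not unimodular.

\begin{lemma}
\label{transitive}
If $M_{R_p}$ contains a frame, then the group generated by the corresponding Eichler transformations acts transitively on the good vectors of~$M_{R_p}$.
\end{lemma}

\begin{proof}
Let $\{e,f\}=\{e_i,f_i\}$. First, an isotropic vector $v$ with $h(v,e)=1$ lies in the orbit of $f$. Indeed, $v=f+ae+u$ with $u\in H_i^\perp$ and $a+\bar a+h(u,u)=0$, and so $v=E(e,u,-a/2)f$.

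Second, suppose that $v$ is good and orthogonal to $H_i$. There is $u\in H_i^\perp$ with $h(v,u)=-1$. Then $E(f,u,0)v=v+f$, which lies in the orbit of $f$ by the first step. Since $e$ and $f$ can be exchanged, $v$ lies in the orbit of both $e_i$ and $f_i$. Applying this to $v=e_2$ and $v=f_2$, we find that the four frame vectors lie in one orbit.

It remains to show that the orbit of any good vector meets $H_1^\perp\cup H_2^\perp$. Suppose not. Choose $v$ in this orbit and a frame vector $e$ such that $a=h(v,e)$ is nonzero and $\br(a)$ is minimal. By symmetry, we may assume $e\in H_1$. For $u\in H_2$, the transformation $E(e,u,0)$ adds $au$ to the $H_2$-component of $v$. By division with remainder, we can choose $u$ so that each of the two coordinates of this component is zero or has smaller $\br$ than $a$. These coordinates are the products with $f_2$ and $e_2$, so both vanish by minimality. The new vector lies in $H_2^\perp$, a contradiction.
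\end{proof}

\begin{proposition}
\label{patch}
If $M_{\Q[t^{\pm1}]}$ contains a frame and $M_{\Lambda_p}$ contains a good vector for every prime $p$, then $M$ contains a good vector.
\end{proposition}

\begin{proof}
Choose an even integer $D>0$ such that the frame is defined over $R=\Lambda[1/D]$. For each prime $p\mid D$, let $v_p\in M_{\Lambda_p}$ be good. By Lemma~\ref{transitive}, $v_p$ is the image of $e_1$ under a product of Eichler transformations $E(e,u,c)$ over $R_p$. Inserting factors $E(e,0,0)=\mathrm{id}$, we arrange that the sequence of frame vectors $e$ in this product is the same for all $p\mid D$.

By the Chinese remainder theorem, $R$ is dense in $\prod_{p\mid D}R_p$. The orthogonal projections onto the $H_i^\perp$ are defined over $R$. We can therefore approximate all parameters $u$ and $c$, for all $p\mid D$ at once, by parameters defined over $R$, with $u$ still in the appropriate $H_i^\perp$. Let $v\in M_R$ be the image of $e_1$ under the resulting product. Then $v$ is good over $R$. The Eichler transformations depend continuously on their parameters, so for a close enough approximation
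$$v\in v_p+pM_{\Lambda_p}\qquad\text{for all } p\mid D.$$
The coordinates of $v$ thus lie in $\Lambda[1/D]$ and in $\Lambda_p$ for all $p\mid D$. Hence $v\in M$.

The ideal $h(v,M)\subset\Lambda$ contains a power of $D$, because $v$ is good over $R$. A maximal ideal containing it would thus contain a prime $p\mid D$. But $v\equiv v_p$ modulo $p$, so $h(v,M)$ maps onto $\Lambda/p\Lambda$. Therefore $h(v,M)=\Lambda$, and $v$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Only the last inequality needs proof. Let $A$ have the minimal size $n=2g_\Z(K)$, so that $M$ contains no good vector. We claim that
\begin{equation}
\label{master}
2g_\Z(K)\leq\max\{l+2y_\Q+6,\ 2r+6\}.
\end{equation}
Otherwise $n\geq l+2y_\Q+8$ and $n\geq2r+8$, since $n$ and $l$ are even. By Proposition~\ref{witt}, the Witt index of $h$ over $\Q(t)$ is at least $y_\Q+2$. Lemma~\ref{pid} provides vectors $v_1,v_2,w_1,w_2$ over $\Q[t^{\pm1}]$, and
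$$e_i=v_i,\qquad f_i=w_i-\tfrac12\sum_{j}h(w_i,w_j)v_j$$
is a frame. By Lemma~\ref{local} and Proposition~\ref{patch}, $M$ contains a good vector. This contradiction proves~\eqref{master}. The theorem follows, since $y_\Q\leq r$ and $l\leq\hs(K)+r+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The group of a torus knot has two generators. After Nielsen moves, one of them generates the abelianisation and the other is null-homologous. The latter generates the Alexander module, which is thus cyclic. The Alexander polynomial of $T(p,q)$ is
$$\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)},$$
a product of distinct cyclotomic polynomials. Each of its prime factors $\pi$ agrees with $\bar\pi$ up to a unit.

For $K\#-J$ we can therefore take $r=2$, and we have $y_\Q\leq1$ and $l=\hs(K\#-J)+2$. Inequality~\eqref{master} gives
$$d_\chi(K,J)\leq2g_\Z(K\#-J)\leq\hs(K\#-J)+10.$$
For a nontrivial torus knot $K$ we have $r=1$ and $y_\Q=0$. The signature function jumps at the simple roots of $\Delta_K$, so $\hs(K)\geq2$ and $l=\hs(K)$. Now~\eqref{master} gives $2g_4(K)\leq\hs(K)+6$. For the trivial knot this is clear. Both lower bounds are instances of $\hs\leq2g_4$.
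\end{proof}

\section{Sizing up torus knots}

It remains to evaluate the signature bound. For $\theta\in[0,1]$, we abbreviate $\sigma_{e^{2\pi i\theta}}$ to $\sigma(\theta,\cdot)$. Let $Q(\theta)=2\theta(1-\theta)$, and let $L_p$ be the piecewise linear function that interpolates $Q$ at the points $j/p$, $0\leq j\leq p$. On $[\frac jp,\frac{j+1}p]$ we have
$$Q(\theta)-L_p(\theta)=2\Bigl(\theta-\frac jp\Bigr)\Bigl(\frac{j+1}p-\theta\Bigr).$$
Thus $Q-L_p$ has period $1/p$ and takes values between $0$ and $1/(2p^2)$. The function $L_p$ is concave and symmetric about $\frac12$. With $\theta_p=\lfloor p/2\rfloor/p$, its maximum is
$$\kappa_p=L_p(\tfrac12)=Q(\theta_p)=2\lfloor p^2/4\rfloor/p^2.$$
Note that $\omega_k=e^{2\pi i\theta_k}$. The following estimate is a standard consequence of the lattice point formula for signatures.

\begin{lemma}
\label{estimate}
For coprime $p,q\geq1$ and all $\theta\in[0,1]$:
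$$|\sigma(\theta,T(p,q))-pqL_p(\theta)|\leq p-1.$$
\end{lemma}

\begin{proof}
Both terms vanish at $\theta=0,1$. The roots of the Alexander polynomial are simple, so at all other points the signature is the average of its one-sided limits. We may thus assume $pq\theta\notin\Z$. By~\cite{Lith}, the signature is then a sum over the pairs $(i,j)$ with $0<i<p$ and $0<j<q$. A pair counts $+1$ if $\theta<\frac ip+\frac jq<\theta+1$, and $-1$ otherwise.

For fixed $i$, exactly $\lfloor q|\theta-\frac ip|\rfloor$ pairs count $-1$. The total contribution of $i$ therefore differs from $q(1-2|\theta-\frac ip|)$ by less than $1$. Finally,
$$\sum_{i=1}^{p-1}\Bigl(1-2\Bigl|\theta-\frac ip\Bigr|\Bigr)=pL_p(\theta),$$
since both sides are linear between consecutive multiples of $1/p$, and equal $2j(p-j)/p$ at $\theta=j/p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ratio}]
Assume $p\leq q$. By Lemma~\ref{estimate} and Theorem~\ref{main},
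$$pq\kappa_p-(p-1)\leq\sigma(T(p,q))\leq2g_4(T(p,q))\leq pq\kappa_p+(p-1)+6.$$
This gives the first statement. The second follows from $2g(T(p,q))=(p-1)(q-1)$ and $\kappa_p\to\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thin}]
Put $\lambda=kN/m^2$ and $\Phi=\lambda L_k-Q$, and write $d=d_\chi(T(m,m+1),T(k,N))$. Let
$$\Sigma(\theta)=\sigma(\theta,T(k,N))-\sigma(\theta,T(m,m+1)).$$
The function $m(m+1)L_m-m^2Q=mL_m-m^2(Q-L_m)$ has absolute value at most $m/2$. Lemma~\ref{estimate} therefore gives
$$|\Sigma-m^2\Phi|\leq\eta,\qquad\text{where }\eta=\tfrac32m+k-2.$$
Together with Theorem~\ref{main}, we obtain
\begin{equation}
\label{profile}
m^2\max|\Phi|-\eta\leq d\leq m^2\max|\Phi|+\eta+10.
\end{equation}
Moreover, $d\geq\Sigma(\theta_k)$, because $\Sigma(\theta_k)$ is the average of its one-sided limits.

Suppose $\lambda=1+\mu$ with $\mu\geq0$. Then $\Phi=\mu L_k-(Q-L_k)$, so
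$$\max\Phi=\mu\kappa_k=\Phi(\theta_k).$$
Since $Q-L_k$ is periodic and $L_k$ is concave and symmetric, $-\Phi$ attains its maximum on $[0,\frac1k]$. There we have $-\Phi(\theta)=2\theta\bigl(1-\lambda\frac{k-1}k-\theta\bigr)$. Hence
$$\max(-\Phi)=\frac{\max\{0,\,1-(k-1)\mu\}^2}{2k^2}.$$
Comparing the two maxima shows that $\max|\Phi|=\Phi(\theta_k)$ if and only if $\mu\geq\mu_k$, that is, $N\geq c(k)m^2$. In this case~\eqref{profile} yields
$$\Sigma(\theta_k)\leq d\leq\Sigma(\theta_k)+2\eta+10=\Sigma(\theta_k)+3m+2k+6,$$
which is the asserted inequality.

For optimality, consider the continuous function $G(\lambda)=\max|\Phi|-\Phi(\theta_k)$. We have just seen that it is positive for $1\leq\lambda<1+\mu_k$. It is also positive for $\lambda<1$, where $\Phi(\theta_k)<0$. By~\eqref{profile}, if $m\to\infty$ and $N/m^2\to c$ with $0<c<c(k)$, then $(d-\Sigma(\theta_k))/m^2$ tends to $G(kc)>0$.
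\end{proof}

\begin{remark}
\label{allN}
Inequality~\eqref{profile} holds for every $N$ coprime to $k$. For $\lambda\leq1$, the function $|\Phi|=(Q-L_k)+(1-\lambda)L_k$ attains its maximum on an interval $[\frac jk,\frac{j+1}k]$ containing $\frac12$, where it is quadratic. Up to an error of at most $\frac32m+k+8$, the distance between $T(m,m+1)$ and $T(k,N)$ is therefore $m^2$ times
$$\max|\Phi|=\begin{cases}
\frac{1-\lambda}2+\frac{\lambda^2}{2k^2}&\text{if }\lambda\leq1\text{ and $k$ is even},\\[3pt]
\frac{1-\lambda}2+\frac{\lambda}{2k^2}&\text{if }\lambda\leq1\text{ and $k$ is odd},\\[3pt]
\frac12\bigl(1-\lambda\frac{k-1}k\bigr)^2&\text{if }1\leq\lambda\leq1+\mu_k,\\[3pt]
(\lambda-1)\kappa_k&\text{if }\lambda\geq1+\mu_k,
\end{cases}$$
where $\lambda=kN/m^2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ar} J.~K.~Arason, \emph{Cohomologische Invarianten quadratischer Formen}, J. Algebra 36 (1975), 448--491.

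\bibitem{BBL} S.~Baader, I.~Banfield, L.~Lewark, \emph{Untwisting 3-strand torus knots}, Bull. Lond. Math. Soc. 52 (2020), 429--436.

\bibitem{BFLL} S.~Baader, P.~Feller, L.~Lewark, L.~Liechti, \emph{On the topological 4-genus of torus knots}, Trans. Amer. Math. Soc. 370 (2018), 2639--2656.

\bibitem{BLMT} S.~Baader, L.~Lewark, F.~Misev, P.~Tru\"ol, \emph{Minimal cobordisms between thin and thick torus knots}, arXiv:2405.13719.

\bibitem{Ba} H.~Bass, \emph{Unitary algebraic $K$-theory}, Lecture Notes in Math. 343, Springer, 1973, 57--265.

\bibitem{BF1} M.~Borodzik, S.~Friedl, \emph{The unknotting number and classical invariants, I}, Algebr. Geom. Topol. 15 (2015), 85--135.

\bibitem{BF2} M.~Borodzik, S.~Friedl, \emph{The unknotting number and classical invariants II}, Glasg. Math. J. 56 (2014), 657--680.

\bibitem{Ei} M.~Eichler, \emph{Quadratische Formen und orthogonale Gruppen}, Springer, 1952.

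\bibitem{EKM} R.~Elman, N.~Karpenko, A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc. Colloq. Publ. 56, 2008.

\bibitem{FL} P.~Feller, L.~Lewark, \emph{Balanced algebraic unknotting, linking forms, and surfaces in three- and four-space}, J. Differential Geom. 127 (2024); arXiv:1905.08305.

\bibitem{Gi} P.~M.~Gilmer, \emph{On the slice genus of knots}, Invent. Math. 66 (1982), 191--197.

\bibitem{HT} I.~Hambleton, P.~Teichner, \emph{A non-extended hermitian form over $\Z[\Z]$}, Manuscripta Math. 93 (1997), 435--442.

\bibitem{Kn} M.~Kneser, \emph{Strong approximation}, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966, 187--196.

\bibitem{Lam} T.~Y.~Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.

\bibitem{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952), 373--390.

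\bibitem{Lith} R.~A.~Litherland, \emph{Signatures of iterated torus knots}, Lecture Notes in Math. 722, Springer, 1979, 71--84.

\bibitem{Liv} C.~Livingston, \emph{Knot 4-genus and the rank of classes in $W(\Q(t))$}, Pacific J. Math. 252 (2011), 113--126.

\bibitem{MC} D.~McCoy, \emph{Null-homologous twisting and the algebraic genus}, arXiv:1908.04043.

\bibitem{OVV} D.~Orlov, A.~Vishik, V.~Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. 165 (2007), 1--13.

\bibitem{Po} M.~Powell, \emph{The four-genus of a link, Levine--Tristram signatures and satellites}, J. Knot Theory Ramifications 26 (2017), 1740008.

\bibitem{Su} V.~Suresh, \emph{Third Galois cohomology group of function fields of curves over number fields}, Algebra Number Theory 14 (2020), 701--729.

\bibitem{Sw} R.~G.~Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. 237 (1978), 111--120.

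\bibitem{Ya} K.~Yanagida, \emph{Blanchfield pairings from the Burau representation and the topological slice genus of positive 3-braid knots}, arXiv:2612.02280.

\end{thebibliography}

\end{document}
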